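\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{The Optimal Rate of Approximation by Polynomial Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Jordan curve is approximated by Julia sets of degree $n$ with error $O(1/n)$, measured by its Green function. The error is $o(1/n)$ only for circles. For smooth curves we find the exact asymptotics of the error, also in the Hausdorff metric. The upper bound extends to finite unions of continua, and its proof shows that all such sets have bounded Widom factors.
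\end{abstract}

\maketitle

For a polynomial $P$ of degree at least $2$, write $\K(P)$ for the filled Julia set, $\mathcal J(P)$ for the Julia set, and $\mathcal L(P)=\C\setminus\K(P)$. Call a nonempty compact set $E\subset\C$ \emph{admissible} if $\C\setminus E$ is connected and $E$ has finitely many components, none of them a point. We use the following notation:
\[
\begin{array}{lcl}
g=g_E&=&\text{the Green function of $\C\setminus E$ with pole at $\infty$, set to $0$ on $E$},\\
E_s&=&\{g\le s\},\\
s_n(E)&=&\inf\{s>0: E\subset\K(P)\subset E_s\text{ for some $P$ of degree $n$}\},\\
\kappa(E)&=&\inf\{\log(R/r):\overline D(a,r)\subset E\subset\overline D(a,R)\text{ for some }a\}.
\end{array}
\]
Note that $\kappa(E)=0$ only for disks. For a Jordan curve $J$ with inside $I$ and outside $O$, we always take $E=I\cup J$. We let $\delta_n(J)$ be the infimum, over $P$ of degree $n$, of the largest of the Hausdorff distances
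\[
d_H(I,\K(P)),\qquad d_H(J,\mathcal J(P)),\qquad d_H(O,\mathcal L(P)).
\]

Lindsey \cite{Li} proved that $\delta_n(J)\to0$. Lindsey and Younsi \cite{LY} introduced $s_n$ and bounded it by $O(\log n/\sqrt n)$. Bialas-Ciez, Kosek and Stawiska \cite{BKS} reached the rate $O(\log n/n)$. The best earlier rates come from Andrievskii's work on lemniscates \cite{An18}: they are $O((\log\log n)^2/n)$ for admissible sets and $O(1/n)$ for unions of disjoint quasidisks.

Theorem \ref{t:upper} shows that every admissible set with nonempty interior satisfies
\[
s_n(E)\le\frac{\kappa(E)+C}{n-1}\qquad(n\ge2),
\]
where $C$ is an absolute constant if $E$ is connected. No regularity of the boundary is assumed. Theorem \ref{t:saturation} shows that this order is optimal for each individual Jordan curve other than a circle:
\[
0<\limsup_{n\to\infty}n\,s_n(E)<\infty .
\]
Theorem \ref{t:rectifiable} gives $\liminf n\,s_n(E)\ge\kappa(E)$ for rectifiable curves. For smooth curves with exterior Riemann map $\Psi$, Theorem \ref{t:smooth} gives
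\[
\lim_{n\to\infty}n\,s_n(E)=\kappa(E),\qquad
\lim_{n\to\infty}n\,\delta_n(J)=\frac{\kappa(E)}2\max_{|\zeta|=1}|\Psi'(\zeta)|.
\]
Along the way, Corollary \ref{c:widom} settles the question of whether continua have bounded Widom factors.

\subsection*{Sources of ideas}
Lemma \ref{l:split} uses Jones's solution formula for the $\bar\partial$ equation \cite{Jo}. It also uses the familiar fact, from the corona problem, that bounded subharmonic functions produce Carleson measures (see \cite[Chapter VIII]{Ga}). Lemma \ref{l:trap} is a form of the trapping argument of \cite{Li,LY}. The use of local symmetries in Theorem \ref{t:saturation} is in the spirit of Levin \cite{Le}.

\section{Level curves and a family of polynomials}

Fix an admissible set $E$. In this section and the next, $C,C_0,C_1,\dots$ are positive constants which depend only on $E$ and are \emph{absolute when $E$ is connected}. The value of $C$ may change from line to line. Put $G_t=\{g<t\}$ and $\gamma_t=\{g=t\}$, and let $\|\cdot\|_X$ be the supremum norm on $X$.

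Suppose first that $E$ is connected. Let $\Psi:\{|\zeta|>1\}\to\C\setminus E$ be a conformal map fixing $\infty$, and set
\[
\psi(w)=\Psi(e^w),\qquad F_m=(\Psi^{-1})^m,\qquad T=1/2.
\]

Suppose instead that $E$ has several components $E^j$, with equilibrium masses $\omega_j$. Choose $T\le1/2$ so that $4T\le\pi\min\omega_j$ and $8T$ is less than each of the finitely many critical values of $g$. Then $G_{8T}\setminus E$ consists of one annulus around each $E^j$. This annulus is the image of the strip $0<\re w<8T$ under a holomorphic map $\psi$ which is injective modulo $2\pi i\omega_j$ and satisfies $g(\psi(w))=\re w$ (see \cite[Section 2]{An18}). We write $\psi$ for any of these maps. For $m\ge1$ and $j\ge2$, choose $\epsilon_j\in[0,1)$ with $m\omega_j+\epsilon_j\in\mathbb Z$. The function $mg+\sum_{j\ge2}\epsilon_j(g_{E^j}-g_{E^1})$ has integer Riesz mass on every component of $E$. Hence it equals $\log|F_m|$ for some $F_m$ holomorphic on $\C\setminus E$.

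In both cases,
\begin{equation}\label{e:F}
C^{-1}e^{mg}\le|F_m|\le Ce^{mg}\quad\text{on }\C\setminus E,
\end{equation}
and $\psi$ is univalent on $D(w,\re w)$ whenever $0<\re w\le4T$. Koebe's theorems give $|\psi''/\psi'|\le4/\re w$ at such $w$, and for $0<s\le x\le4T$ they give
\begin{gather}
(s/x)^4\le|\psi'(x+iy)/\psi'(s+iy)|\le(x/s)^4,\label{e:dist}\\
D\bigl(\psi(s+iy),\tfrac s4|\psi'(s+iy)|\bigr)\subset\{0<g<2s\}.\label{e:quarter}
\end{gather}
Moreover, any two values of $|\psi'|$ on the line $\re w=T$ have ratio at most $C$.

Let $U_t=G_{4t}$ for $0<t<T$, and let $U_T=\C$. Suppose that $h$ is holomorphic near $\gamma_s$. We say that a holomorphic function $u$ on $U_t\setminus\gamma_s$ has \emph{jump} $h$ if the function equal to $u$ where $g<s$, and to $u+h$ where $g>s$, extends holomorphically across $\gamma_s$. The Cauchy integral of $h$ over $\gamma_s$ is an example. The next lemma provides such a function with a bound that depends only on the ratio $t/s$.

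\begin{lemma}\label{l:split}
Let $0<s\le t\le T$ and let $h$ be holomorphic near $\gamma_s$. There is a holomorphic function $u$ on $U_t\setminus\gamma_s$ with jump $h$ such that
\[
|u|\le C(t/s)^9\|h\|_{\gamma_s}\quad\text{on }U_t\setminus\{0<g<2s\}.
\]
\end{lemma}

\begin{proof}
If $t=T$, take the Cauchy integral. Let $d$ be one of the values of $|\psi'|$ on $\re w=T$. By \eqref{e:dist}, $\gamma_s$ has length at most $C(T/s)^4d$. By \eqref{e:dist} and \eqref{e:quarter}, its distance from the complement of $\{0<g<2s\}$ is at least $C^{-1}(s/T)^5d$. The bound follows.

Let $t<T$. We treat each component $U$ of $G_{4t}$ separately. It is a Jordan domain. Identify it conformally with the unit disk $\D$, and let $\gamma\subset\D$ correspond to $\gamma_s\cap U$. Put $\rho(\zeta,z)=|\zeta-z|/|1-\bar\zeta z|$. We need two estimates.

The first is
\begin{equation}\label{e:sep}
\rho(\zeta,z)\ge\tfrac1{64}(s/4t)^5\qquad\text{for }\zeta\in\gamma,\ z\notin\{0<g<2s\}.
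\end{equation}
In the original coordinate, write $\zeta=\psi(s+iy)$. By \eqref{e:dist}, its distance $d$ to $\partial U$ is at most $4t(4t/s)^4|\psi'(s+iy)|$. If $\rho=\rho(\zeta,z)\le1/2$, Koebe's theorems place $z$ within $4d\rho/(1-\rho)^2\le16d\rho$ of $\zeta$. Comparing with \eqref{e:quarter} gives \eqref{e:sep}.

From now on we work in $\D$. The second estimate is
\begin{equation}\label{e:carleson}
\int_\gamma\frac{1-|z|^2}{|1-\bar\zeta z|^2}\,|d\zeta|\le\Lambda:=\frac{16\pi t}s\qquad(z\in\D).
\end{equation}
The Schwarz--Pick lemma, applied to the map $D(s+iy,s)\to\D$ induced by $\psi$, gives $|\nabla g(\zeta)|\ge s/(1-|\zeta|^2)$ on $\gamma$. The superharmonic function $4t-\max(g,s)$ vanishes on $\partial\D$, so it is the Green potential of its Riesz measure:
\[
4t-\max(g(z),s)=\frac1{2\pi}\int_\gamma\log\frac1{\rho(\zeta,z)}\,|\nabla g(\zeta)|\,|d\zeta|.
\]
Now \eqref{e:carleson} follows from
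\[
\log\frac1\rho\ge\frac{1-\rho^2}2=\frac{(1-|z|^2)(1-|\zeta|^2)}{2|1-\bar\zeta z|^2}.
\]

Following Jones, define
\begin{align*}
H(\zeta,z)&=\frac1\Lambda\int_{\{w\in\gamma:\,|w|\ge|\zeta|\}}\frac{1+\bar wz}{1-\bar wz}\,|dw|,\\
k(\zeta,z)&=\frac{1-|\zeta|^2}{1-\bar\zeta z}\,e^{H(\zeta,\zeta)-H(\zeta,z)},\qquad
u(z)=\frac1{2\pi i}\int_\gamma\frac{k(\zeta,z)h(\zeta)}{\zeta-z}\,d\zeta .
\end{align*}
The kernel $k$ is bounded and holomorphic in $z$, and $k(\zeta,\zeta)=1$. So $u$ differs from the Cauchy integral of $h$ by a holomorphic function on $\D$, and therefore has jump $h$.

For $|w|\ge|\zeta|$ we have $1-|w\zeta|^2\le2(1-|\zeta|^2)$, so $\re H(\zeta,\zeta)\le2$ by \eqref{e:carleson}. Fix $z\notin\{0<g<2s\}$, and on $\gamma$ define
\[
d\nu(w)=\frac{1-|w|^2}{\Lambda|1-\bar wz|^2}\,|dw|,\qquad Y(\zeta)=\nu\{w:|w|\ge|\zeta|\}.
\]
Then $\re H(\zeta,z)\ge Y(\zeta)$. Also $\nu\{Y\le x\}\le x$ for all $x\ge0$, so $\int e^{-Y}d\nu\le\int_0^\infty xe^{-x}dx=1$. Hence, by \eqref{e:sep},
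\[
|u(z)|\le\frac{e^2\Lambda\|h\|_\gamma}{2\pi\min_{\zeta\in\gamma}\rho(\zeta,z)}\int_\gamma e^{-Y}d\nu\le C(t/s)^6\|h\|_\gamma.\qedhere
\]
\end{proof}

Using Lemma \ref{l:split} twice, we can make the solution exponentially small on $E$.

\begin{lemma}\label{l:weighted}
There is a constant $L\ge2$, absolute if $E$ is connected, with the following property. Let $0<t\le T$, let $m$ be an integer with $mt\ge L$, and let $h$ be holomorphic near $\gamma_t$. Then there is a holomorphic function $v$ on $U_t\setminus\gamma_t$ with jump $h$ such that
\begin{enumerate}
\item $\|v\|_E\le C(mt)^9e^{-mt}\|h\|_{\gamma_t}$,
\item $\|v\|_{\gamma_{2t}}\le Ce^{mt}\|h\|_{\gamma_t}$, and
\item if $t=T$, then $v(z)=O(|z|^m)$ as $z\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:split} with $s=1/m\le t/2$ and jump $F_m$, obtaining $u_1$. The function equal to $u_1$ where $g<s$ and to $u_1+F_m$ where $g>s$ extends to a holomorphic function $B$ on $U_t$. It satisfies
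\[
|B|\le C(mt)^9\ \text{ on }E,\qquad|B-F_m|\le C(mt)^9\ \text{ on }U_t\setminus G_t.
\]
If $L$ is large enough, \eqref{e:F} gives $C^{-1}e^{mg}\le|B|\le Ce^{mg}$ on $U_t\setminus G_t$.

Now apply Lemma \ref{l:split} with $s=t$ and jump $h/B$. This gives $u_2$ with $|u_2|\le Ce^{-mt}\|h\|_{\gamma_t}$ on $E$ and on $U_t\setminus G_{2t}$. Take $v=Bu_2$.
\end{proof}

\begin{theorem}\label{t:Q}
For every $n\ge1$ there is a polynomial $Q_n$ of degree $n$ such that
\[
\|Q_n\|_E\le C\qquad\text{and}\qquad|Q_n-F_n|\le Ce^{ng/2}\ \text{ on }\C\setminus E.
\]
\end{theorem}

\begin{proof}
It suffices to find an entire function $Q$ with $\|Q\|_E\le C$ and $Q-F_n=O(|z|^{n/2})$ at $\infty$. By \eqref{e:F}, such a $Q$ is a polynomial of degree $n$. The second inequality then follows from the maximum principle for $\log|Q-F_n|-ng/2$ on $\C\setminus E$.

If $nT<8L$, apply Lemma \ref{l:split} with $s=t=T$ and jump $F_n$. Take $Q=u$ on $G_T$ and $Q=u+F_n$ outside $E_T$.

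Otherwise, choose $N\ge0$ so that the levels $t_k=2^{k-N}T$, $0\le k\le N$, satisfy $8L\le nt_0<16L$. Put
\[
\theta_k=\frac12-\frac1{k+4}\quad(k\ge-1),\qquad m_k=\lfloor\theta_kn\rfloor .
\]
For $0\le k\le N$ we have $m_kt_k\ge nt_0/4-1\ge L$.

We construct functions $f_k$ holomorphic near $E_{t_k}$, starting from $f_0=0$. Given $f_k$, let $v_k$ come from Lemma \ref{l:weighted} with $t=t_k$, $m=m_k$ and $h=f_k-F_n$. Set
\[
f_{k+1}=f_k-v_k\ \text{ on }G_{t_k},\qquad f_{k+1}=F_n-v_k\ \text{ on }U_{t_k}\setminus E_{t_k}.
\]
By the jump condition, $f_{k+1}$ extends holomorphically to $U_{t_k}$, which contains $E_{2t_k}$. In particular $Q=f_{N+1}$ is entire, and $Q-F_n=O(|z|^{n/2})$ by part (iii) of the lemma.

It remains to bound $Q=-\sum_kv_k$ on $E$. Let $M_k=\|f_k-F_n\|_{\gamma_{t_k}}$. Then $M_0\le C$, and $M_{k+1}\le Ce^{m_kt_k}M_k$ by part (ii). Since $\sum_{j<k}t_j\le t_k$, we get
\[
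M_k\le C^{k+1}\exp(\theta_{k-1}nt_k).
\]
On the other hand,
\[
m_kt_k-\theta_{k-1}nt_k\ge(\theta_k-\theta_{k-1})nt_k-1\ge\frac{2^k}{(k+4)^2}-1,
\]
and $m_kt_k\le8L\cdot2^k$. So part (i) gives
\[
\|Q\|_E\le\sum_{k=0}^\infty C^{k+2}\,2^{9k}\exp\Bigl(-\frac{2^k}{(k+4)^2}\Bigr).
\]
This series converges, and its sum does not depend on $n$.
\end{proof}

By Theorem \ref{t:Q} and \eqref{e:F}, there is a constant $C_0\ge2$ such that
\begin{equation}\label{e:Q}
|Q_n|\le Ce^{ng}\ \text{ on }\C,\qquad|Q_n|\ge C^{-1}e^{ng}\ \text{ on }\{g\ge C_0/n\}.
\end{equation}
The \emph{Widom factor} $W_n(E)$ is the minimum of $\|p\|_E/\capa(E)^n$ over monic polynomials $p$ of degree $n$.

\begin{corollary}\label{c:widom}
For every admissible set $E$ and every $n\ge1$,
\begin{enumerate}
\item $W_n(E)\le C$, and
\item $E\subset\{|Q_n|\le\|Q_n\|_E\}\subset E_{C/n}$.
\end{enumerate}
A single constant $C$ serves for all connected $E$.
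\end{corollary}

\begin{proof}
Letting $z\to\infty$ in \eqref{e:Q} shows that the leading coefficient of $Q_n$ has modulus at least $C^{-1}\capa(E)^{-n}$. This gives (i). Part (ii) is immediate from \eqref{e:Q}.
\end{proof}

\section{Polynomial Julia sets between level curves}

\begin{lemma}\label{l:trap}
Let $X,Y$ be compact sets with $D(a,r)\subset X\subset Y\subset\overline D(a,R)$. Let $P$ be a polynomial of degree at least $2$ with $|P-a|<r$ on $X$ and $|P-a|>R$ on the closure of $\C\setminus Y$. Then $X\subset\operatorname{int}\K(P)$ and $\K(P)\subset Y$.
\end{lemma}

\begin{proof}
The disk $D(a,r)$ is mapped into itself, and its preimage is a neighborhood of $X$. The set $\C\setminus Y$ is also mapped into itself. On this set $|z-a|/|P(z)-a|$ is at most its maximum on $\partial Y$, which is less than $1$. So all orbits in $\C\setminus Y$ escape.
\end{proof}

\begin{theorem}\label{t:upper}
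Let $E$ be admissible and let $n\ge2$.
\begin{enumerate}
\item Some polynomial $P$ of degree $n$ satisfies $\|g_{\K(P)}-g\|_\C\le C/n$.
\item If $E$ has nonempty interior, some polynomial $P$ of degree $n$ satisfies
\[
E\subset\operatorname{int}\K(P),\qquad\K(P)\subset E_s,\qquad\text{where }s=\frac{\kappa(E)+C}{n-1}.
\]
\end{enumerate}
If $E$ is connected, then $C$ is absolute, and in \textup{(ii)} we can take $P$ hyperbolic with $\mathcal J(P)$ a quasicircle.
\end{theorem}

\begin{proof}
(i) After an affine conjugacy, $0\in E$ and $\capa(E)=1$. Then $|g(z)-\log^+|z||\le C$. This constant is absolute for connected $E$, since then $E\subset\overline D(0,4)$. Take $P=Q_n$. By \eqref{e:Q}, $|g\circ P-ng|\le C$ on $\C$. Since $g_{\K(P)}=\lim n^{-k}g\circ P^{\circ k}$, a telescoping sum gives $|g_{\K(P)}-g|\le C/(n-1)$.

(ii) If $E$ is connected, Theorem \ref{t:Q} and Cauchy's estimate on $D(w,1/n)$ give
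\[
|(Q_n\circ\psi)'(w)-ne^{nw}|\le Cne^{n\re w/2}\qquad(n\re w\ge2).
\]
In that case we enlarge $C_0$ so that $E_{C_0/n}$ contains all critical points of $Q_n$.

Choose disks $\overline D(a,r)\subset E\subset\overline D(a,R)$ with $\log(R/r)\le\kappa(E)+1$. By \eqref{e:Q}, $|Q_n|\le C_1$ on $X=E_{C_0/n}$. Put
\[
P=a+\frac r{2C_1}Q_n .
\]
Then $|P-a|\le r/2$ on $X$. For $s\ge C_0/n$ we have $|P-a|\ge re^{ns}/C_2$ on $\{g\ge s\}$. Also $E_s\subset\overline D(a,Re^s)$, because $g(z)\ge\log(|z-a|/R)$. So Lemma \ref{l:trap} applies with $Y=E_s$ once $s\ge C_0/n$ and $(n-1)s>\log(C_2R/r)$. This proves the inclusions.

The disk $D(a,r)$ is attracted to a fixed point inside it. If $E$ is connected, so is $X$, and hence the immediate basin of this point contains every finite critical point. Thus $P$ is hyperbolic with exactly two Fatou components, and so $\mathcal J(P)$ is a quasicircle \cite[Section VI.2]{CG}.
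\end{proof}

For a Jordan curve, $\psi$ extends continuously to $\re w\ge0$, and the extension is injective modulo $2\pi i$.

\begin{corollary}\label{c:hausdorff}
For every Jordan curve $J$, with $s$ as in Theorem \ref{t:upper},
\[
\delta_n(J)\le\max_y\operatorname{diam}\psi([0,s]+iy).
\]
In particular, $\delta_n(J)=O(n^{-\alpha})$ if $\Psi$ is $\alpha$-H\"older up to the unit circle.
\end{corollary}

\begin{proof}
The arcs $\psi([0,s]+iy)$ cover $E_s\setminus I$. This set contains $J$, $\mathcal J(P)$ and the symmetric differences $I\triangle\K(P)$ and $O\triangle\mathcal L(P)$. Each arc joins a point of $J\subset\K(P)$ to a point of $\overline{\mathcal L(P)}$, so it also meets $\mathcal J(P)$.
\end{proof}

\section{Rescaling limits and lower bounds}

In this section and the next, $E$ is bounded by a Jordan curve $J$, and constants may depend on $J$. We write $x=\re z$ and $x^+=\max(x,0)$.

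If $P$ has degree $n$ and $E\subset\K(P)\subset E_s$, then $g-s\le g_{\K(P)}\le g$. Since $g_{\K(P)}\circ P=ng_{\K(P)}$, it follows that
\begin{equation}\label{e:functional}
ng-ns\le g\circ P\le ng+s\quad\text{on }\C.
\end{equation}
We will magnify \eqref{e:functional} near a point of $J$. The next lemma controls the limits.

\begin{lemma}\label{l:entire}
Let $f$ be a nonconstant entire function with $|f(z)|\le Ce^{x^+}$, and let $\alpha\le\beta$. Suppose that $f(z)\in E$ for $x<\alpha$ and $f(z)\notin I$ for $x>\beta$. Then $\beta-\alpha\ge\kappa(E)$.
\end{lemma}

\begin{proof}
After a translation, $\alpha>0$. Since $f$ is open, it maps $\{x<\alpha\}$ into $I$ and $\{x>\beta\}$ into $O$. For $b\in J$ and real $X$, put $u_b(X)=\log|f(X)-b|$. All limits below are taken as $X\to+\infty$.

The Schwarz--Pick lemma and Koebe's theorem give $\operatorname{dist}(f(-X),J)\ge cX^{-2}$ for some $c>0$ and all $X\ge1$. So $u_b(-X)=O(\log X)$.

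For large $C'$, the function $x+C'-\log|f-b|$ is positive and harmonic on $\{x>\beta\}$. Its Herglotz representation shows that $u_b'(X)$ tends to a limit $\tau\le1$. Suppose that $\tau\le0$. For $\epsilon>0$, the function $(f-b)e^{-\epsilon z}$ is then bounded on the positive real axis and on the imaginary axis. By the Phragm\'en--Lindel\"of principle, applied first in each quadrant, it is bounded in the right half-plane by $\|f-b\|_{i\mathbb R}$. Letting $\epsilon\to0$ shows that $f$ is bounded, a contradiction. So $0<\tau\le1$ and $f(X)\to\infty$. It follows that $u_b(X)-u_{b'}(X)\to0$ for $b,b'\in J$, and that $\tau$ does not depend on $b$.

The zeros $z_j$ of $f-b$ lie in the strip $\alpha\le x\le\beta$ and satisfy $\sum|z_j|^{-2}<\infty$. Hence $\sum\re(1/z_j)<\infty$, and Hadamard's factorization gives
\[
u_b(X)=p_b+q_bX+\sum_j\log|1-X/z_j|
\]
with real $p_b,q_b$. For $X>0$ we have $|X+2\alpha-z_j|\le|X+z_j|\le|X+2\beta-z_j|$. Therefore
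\[
u_b(X+2\alpha)-2q_b(X+\alpha)\le u_b(-X)\le u_b(X+2\beta)-2q_b(X+\beta).
\]
Dividing by $X$ shows that $2q_b=\tau$. The upper bound for $b$ and the lower bound for $b'$ now give
\begin{align*}
u_b(-X)-u_{b'}(-X)&\le u_b(X+2\beta)-u_{b'}(X+2\alpha)-\tau(\beta-\alpha)\\
&=\tau(\beta-\alpha)+o(1).
\end{align*}
Let $a\in E$ be a limit point of $f(-X)$. Then $|a-b|\le e^{\beta-\alpha}|a-b'|$ for all $b,b'\in J$. Thus $a\in I$ and $\kappa(E)\le\beta-\alpha$.
\end{proof}

Call $z_0\in J$ \emph{flat} if, for some $c\ne0$, the functions $z\mapsto ng(z_0+cz/n)$ are locally uniformly bounded and converge to $x^+$ at each point off the imaginary axis.

\begin{theorem}\label{t:rectifiable}
If $J$ has a flat point, then $\liminf n\,s_n(E)\ge\kappa(E)$. Every rectifiable Jordan curve has a flat point.
\end{theorem}

\begin{proof}
Let $\beta=\liminf n\,s_n(E)$. Along a subsequence, choose $P_n$ of degree $n$ with $E\subset\K(P_n)\subset E_{(\beta+o(1))/n}$. By \eqref{e:functional}, the functions $P_n(z_0+cz/n)$ are locally uniformly bounded, and any limit $f$ of them satisfies
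\[
x^+-\beta\le g\circ f\le x^+.
\]
So Lemma \ref{l:entire} applies with $\alpha=0$, and $\beta\ge\kappa(E)$.

Let $J$ be rectifiable, and let $\mu$ be its equilibrium measure. At almost every $z_0\in J$ with respect to length, both the interior and the exterior Riemann map have a finite nonzero angular derivative \cite[Section 6.3]{Po}. At almost every $z_0$ we also have $\mu(D(z_0,r))=O(r)$, as for any finite measure. Fix a point $z_0=\psi(iy_0)$ with these properties, and let $c=\psi'(iy_0)$.

Since $n(\psi(iy_0+w/n)-z_0)/c\to w$ locally uniformly for $\re w>0$, we have $ng(z_0+cz/n)\to x$ for $x>0$. In the same way, the rescaled copies of $I$ eventually contain each point of an open half-plane with $0$ on its boundary. This half-plane misses $\{x>0\}$, so it is $\{x<0\}$. Finally, by Jensen's formula the mean of $g$ on $\partial D(z_0,r)$ is $\int_0^r\mu(D(z_0,t))\,dt/t=O(r)$. As $g$ is nonnegative and subharmonic, $g(z)=O(|z-z_0|)$. So $z_0$ is flat.
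\end{proof}

Some hypothesis is needed to bound the lower limit, since $s_{d^k}(E)=0$ for all $k$ when $E$ is itself a filled Julia set of degree $d$. For the upper limit none is needed.

\begin{theorem}\label{t:saturation}
If $J$ is a Jordan curve and $s_n(E)=o(1/n)$, then $J$ is a circle.
\end{theorem}

\begin{proof}
By Theorem \ref{t:rectifiable}, it suffices to find a flat point. By \eqref{e:functional}, there are polynomials $P_n$ with $\|g\circ P_n-ng\|_\C\to0$.

\emph{Step 1: dilations.} We find a disk $V$ centered on $J$ and, for every $\lambda>0$, a holomorphic map $\sigma_\lambda:V\to\C$ with $g\circ\sigma_\lambda=\lambda g$.

Let $z_0$ be a point of $E$ of largest modulus, and let $M(r)$ be the maximum of $g$ on $\overline D(z_0,r)$. Then $M(r)\ge\log(1+r/|z_0|)$. So there are $r_j\to0$ with $M(2r_j)\le4M(r_j)$. The functions $u_j(z)=g(z_0+r_jz)/M(r_j)$ are at most $4$ on $D(0,2)$. They vanish at $0$ and have maximum $1$ on $\overline\D$. Put
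\[
f_{\lambda,j}(z)=P_{\lceil\lambda/M(r_j)\rceil}(z_0+r_jz).
\]
For each $\lambda$ we have $g\circ f_{\lambda,j}-\lambda u_j\to0$ uniformly on $D(0,2)$, so the sequence $f_{\lambda,j}$ is bounded there. Pass to a subsequence along which $f_{1,j}\to f_1$. Then $u_j\to g\circ f_1$ locally uniformly. So $f_1$ is nonconstant, and its image meets both $E$ and $O$, hence also $J$. For each $\lambda$, a further subsequence gives $f_\lambda$ with $g\circ f_\lambda=\lambda\,g\circ f_1$. Choose a disk $V$, centered on $J$, on which $f_1$ has an inverse branch, and put $\sigma_\lambda=f_\lambda\circ f_1^{-1}$.

\emph{Step 2: translations.} Write $W(y,\eta)=\{w:|w-iy|\le\eta,\ \re w\ge0\}$. Choose $W=W(y_0,\eta)$ with $\eta<1$ and $\psi(W)\subset V$. On the interior of $W$, the map $\sigma_\lambda\circ\psi$ lifts through $\psi$ to a holomorphic function with real part $\lambda\re w$. So there is a real $b_\lambda$ with
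\[
\sigma_\lambda(\psi(w))=\psi(\lambda w+ib_\lambda)\qquad(w\in W).
\]
Given $\theta\in(0,\eta/2)$, take $\lambda=2\pi/\theta$. Since $\psi$ has period $2\pi i$, we get $\sigma_\lambda(\psi(w+i\theta))=\sigma_\lambda(\psi(w))$ on $W(y_0,\eta/2)$. Choose a rational $y$ with $|y-y_0|<\eta/2$ and $\sigma_\lambda'(\psi(iy+i\theta))\ne0$. Compose $\sigma_\lambda$ with its local inverse taking values near $\psi(iy+i\theta)$. For suitable integers $k,l$, this gives a holomorphic map $\tau_\theta$ from $V'=D(\psi(iy),1/k)$ to $V$ such that
\begin{equation}\label{e:translate}
\psi(w)\in V'\quad\text{and}\quad\tau_\theta(\psi(w))=\psi(w+i\theta)\qquad\text{for }w\in W'=W(y,1/l).
\end{equation}
There are only countably many triples $(y,k,l)$. By Baire's theorem, one triple serves for a dense subset of an interval $[\theta_1,\theta_2]\subset(0,\eta/2)$. The maps $\tau_\theta$ are uniformly bounded and are determined by \eqref{e:translate}. By Montel's theorem, uniformly bounded holomorphic maps $\tau_\theta$ on $V'$ satisfying \eqref{e:translate} therefore exist for all $\theta\in[\theta_1,\theta_2]$, and they depend continuously on $\theta$.

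\emph{Step 3: averaging.} The function $S=\int_{\theta_1}^{\theta_2}\tau_\theta\,d\theta$ is holomorphic on $V'$. In the interior of $W'$,
\[
S'(\psi(w))\,\psi'(w)=\int_{\theta_1}^{\theta_2}\psi'(w+i\theta)\,d\theta=-i\bigl(\psi(w+i\theta_2)-\psi(w+i\theta_1)\bigr).
\]
The right side is continuous and has no zeros on $W'$. In particular $S'\not\equiv0$, so there is $y_1$ with $|y_1-y|<1/l$ and $S'(\psi(iy_1))\ne0$. Near $iy_1$, the derivative $\psi'$ then extends continuously and without zeros to the imaginary axis. Since $g=\re\psi^{-1}$ on $\overline O$ and $g=0$ elsewhere, the point $\psi(iy_1)$ is flat.
\end{proof}

\section{Smooth curves and Hausdorff distance}

Call $J$ \emph{smooth} if $\Psi'$ extends continuously and without zeros to $|\zeta|\ge1$. Dini-smooth curves, and in particular $C^{1,\alpha}$ curves, have this property \cite[Section 3.3]{Po}.

A smooth curve is of class $C^1$, and $g|_{\overline O}$ extends to a function $\tilde g\in C^1(\C)$ which is negative on $I$. For small $t>0$, the set $E_{-t}=\{\tilde g\le-t\}$ is a closed Jordan domain. Let $g_t$ be its Green function. Put $A_{y,t}(z)=\psi(iy)+t\psi'(iy)z$. Then
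\begin{equation}\label{e:linear}
t^{-1}\tilde g(A_{y,t}(z))\to x\qquad(t\to0),
\end{equation}
uniformly in $y$ and locally uniformly in $z$.

\begin{lemma}\label{l:inner}
If $J$ is smooth, then $\|g_t-(\tilde g+t)^+\|_\C=o(t)$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $m_t=\max_Jg_t$. By the maximum principle, $g\le g_t\le g+m_t$. Take any sequences $t_j\to0$ and $y_j$, and put
\[
u_j=g_{t_j}\circ A_{y_j,t_j}/\max(m_{t_j},t_j).
\]
These functions are nonnegative, subharmonic and locally uniformly bounded. By \eqref{e:linear}, they eventually vanish on each compact subset of $\{x<-1\}$, and are eventually harmonic near each compact subset of $\{x>-1\}$. By the two-constants theorem, $u_j\le C(x+1)^++o(1)$ on each compact set. So a subsequence converges locally uniformly to a continuous function which vanishes for $x\le-1$ and is nonnegative and harmonic for $x>-1$. Such a function equals $\lambda(x+1)^+$ for some $\lambda\ge0$.

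Suppose that $m_{t_j}\ge2t_j$ along some sequence. Choose $y_j$ so that $u_j(0)=1$. Then $\lambda=1$, whereas $g_t\le g+m_t$ gives $\lambda(x+1)\le x/2+1$ for $x>0$. This is impossible, so $m_t<2t$ for small $t$.

Hence every sequence $t_j^{-1}g_{t_j}\circ A_{y_j,t_j}$ has a subsequence converging to some $\lambda(x+1)^+$, with $x\le\lambda(x+1)\le x+2$ for $x>0$. This forces $\lambda=1$. For small $t$, each point of $E\setminus E_{-t}$ has the form $A_{y,t}(x)$ with $-2\le x\le0$. So $g_t-(\tilde g+t)^+=o(t)$ uniformly on $E\setminus E_{-t}$. This difference vanishes on $E_{-t}$ and is harmonic on $O\cup\{\infty\}$, so the estimate holds everywhere.
\end{proof}

\begin{lemma}\label{l:band}
Let $J$ be smooth, and let $\alpha,\beta$ be real numbers with $\beta-\alpha>\kappa(E)$. For all large $n$ there is a polynomial $P$ of degree $n$ with $E_{\alpha/n}\subset\K(P)\subset E_{\beta/n}$.
\end{lemma}

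\begin{proof}
Choose $a,r,R$ and $\epsilon>0$ with $\overline D(a,r)\subset I$, $E\subset D(a,R)$ and $\log(R/r)+3\epsilon<\beta-\alpha$. Let $\ell$ be a large constant, and let $Q$ be the polynomial of degree $n$ given by Theorem \ref{t:Q} for the connected set $E_{-\ell/n}$. The constant in that theorem is absolute. So by Lemma \ref{l:inner}, uniformly on $\{n\tilde g\ge\alpha\}$,
\[
\log|Q|=n\tilde g+\ell+O(e^{-(\ell+\alpha)/2})+o(1)\qquad(n\to\infty).
\]
Fix $\ell$ so that the total error is less than $\epsilon$ for large $n$. Put $P=a+re^{-\ell-\alpha-2\epsilon}Q$. Then $|P-a|<r$ on $\partial E_{\alpha/n}$, and hence on $E_{\alpha/n}$. On $\{n\tilde g\ge\beta\}$ we have $|P-a|\ge re^{\beta-\alpha-3\epsilon}>R$. For large $n$, Lemma \ref{l:trap} applies.
\end{proof}

\begin{theorem}\label{t:smooth}
Let $J$ be a smooth Jordan curve and let $M=\max_{|\zeta|=1}|\Psi'(\zeta)|$. Then
\begin{enumerate}
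\item $n\,s_n(E)\to\kappa(E)$, and
\item $n\,\delta_n(J)\to M\kappa(E)/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{t:rectifiable} and from Lemma \ref{l:band} with $\alpha=0$.

For the upper bound in (ii), let $\beta'>\beta>\kappa(E)/2$, and take $P$ from Lemma \ref{l:band} with $\alpha=-\beta$. The collar $\{|\tilde g|\le\beta/n\}$ contains $J$, $\mathcal J(P)$, $I\triangle\K(P)$ and $O\triangle\mathcal L(P)$. By \eqref{e:linear}, for large $n$ it is covered by the normal segments $A_{y,1/n}([-\beta',\beta'])$. Each segment has its midpoint on $J$. Its inner half lies in $E$ and ends in $\K(P)$, and its outer half lies in $\overline O$ and ends in $\mathcal L(P)$. In particular, it meets $\mathcal J(P)$. Each half has length at most $M\beta'/n$, so all three Hausdorff distances are at most $M\beta'/n$.

For the lower bound, let $\delta=\liminf n\,\delta_n(J)$. Along a subsequence, choose $P_n$ of degree $n$ for which all three distances are at most $(\delta+o(1))/n$. Then $E_{-C/n}\subset\K(P_n)\subset E_{C/n}$. Lemma \ref{l:inner} gives $\|g_{\K(P_n)}-g\|_\C=O(1/n)$, and so $\|g\circ P_n-ng\|_\C=O(1)$.

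Choose $y$ with $|\psi'(iy)|=M$. A subsequence of $P_n\circ A_{y,1/n}$ converges to an entire function $f$ for which $g\circ f-x^+$ is bounded. Thus $f$ is nonconstant and $|f|\le Ce^{x^+}$. The point $A_{y,1/n}(z)$ lies at distance $(M|x|+o(1))/n$ from $J$. If $x<-\delta/M$, it therefore lies in $\K(P_n)$ for large $n$. So does its image under $P_n$, and hence $f(z)\in E$. Likewise, if $x>\delta/M$, the point and its image lie in $\mathcal L(P_n)$, and hence $f(z)\notin I$. Lemma \ref{l:entire} gives $2\delta/M\ge\kappa(E)$.
\end{proof}

For example, an ellipse with semi-axes $a>b$ has $\kappa=\log(a/b)$ and $M=a$. Its best Hausdorff error in degree $n$ is therefore asymptotic to $\frac a{2n}\log\frac ab$.

\section{Discussion}

Lindsey \cite{Li} asked which polynomials of a given degree have Julia sets within a given distance of a given shape. For smooth curves, and for approximation in the sense of her theorem, Theorem \ref{t:smooth} gives the asymptotic threshold for such polynomials to exist. That the approximating Julia sets can be taken to be quasicircles was shown in \cite{LY}; Theorem \ref{t:upper} achieves this at the optimal rate.

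Corollary \ref{c:widom}(ii) removes the factor $(\log\log n)^2$ from Andrievskii's rate in Hilbert's lemniscate theorem \cite{An18}. Widom \cite{Wi} proved that $W_n$ is bounded for finite unions of smooth curves and arcs. Boundedness was also known for quasidisks \cite{An17,AN}. For general finite unions of continua the known bound was $O(\log n)$ \cite{An17}, and boundedness was open; see \cite{Ru} and \cite[Section 1.3]{La}.

Bayraktar \cite[Theorem 7.1]{Ba} showed that the rate in Theorem \ref{t:upper}(i) forces bounded Widom factors, so that question could not have been avoided here. The same paper records an example, due to Alpan and Zinchenko, of a regular compact subset of $\mathbb R$ for which this rate fails \cite[Remark 7.9]{Ba}. So the restriction to finitely many components cannot simply be dropped from Theorem \ref{t:upper}(i).

For rectifiable curves we have shown that every limit point of $n\,s_n(E)$ lies in $[\kappa(E),\kappa(E)+C]$. The constant $C$ cannot be replaced by $0$. To see this, let $E^{(k)}$ be the closed unit disk with a small right-angled spike attached, where the spike shrinks as $k\to\infty$. Then $\kappa(E^{(k)})\to0$. Put $\beta_k=\liminf_n n\,s_n(E^{(k)})$. Magnifying \eqref{e:functional} at the tip, at scale $n^{-3/2}$, gives entire functions $f_k$ with
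\[
u-\beta_k\le g_{E^{(k)}}\circ f_k\le u,\qquad\text{where }u(z)=(\re z^{2/3})^+.
\]
If $\beta_k\to0$, a limit $f$ of the $f_k$ satisfies $\log^+|f|=u$, so $\{|f|\le1\}$ is a quadrant. This is impossible, since for a nonconstant holomorphic $f$ this set has density $1/2$ at each of its boundary points.

We have not determined the exact constant beyond the smooth case, and our value of $C$ is very large.

\bigskip
\noindent\textbf{Question.} Does $n\,s_n(E)$ converge when $E$ is a polygon, and if so, to what?

\bigskip
\noindent\textbf{Question.} What is the supremum of $W_n(E)$ over all $n$ and all continua $E$?

\end{document}
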